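\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\D}{\mathfrak D}
\newcommand{\p}{\mathfrak p}
\newcommand{\rH}{\widetilde H}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Integral Homology of Large Random Simplicial Complexes\\ and the Critical Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the homological domination principle of Costa and Farber holds over the integers. In particular, a multi-parameter random simplicial complex has no reduced integral homology below its critical dimension. We also find the sharp threshold, and the limit law in the critical window, for the vanishing of each integral homology group. As an application we prove Kahle's bouquet-of-spheres conjecture for random clique complexes, in the optimal range of the edge probability.
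\end{abstract}

\section{Introduction}

This paper is about the integral homology of the multi-parameter random simplicial complexes of Costa and Farber \cite{CF1}. The model has one probability $p_i$ for each dimension $i$. It contains both the Linial--Meshulam--Wallach complexes \cite{LM}, \cite{MW} and the clique complexes $X(n,p)$ of random graphs \cite{K09}. In \cite{CF3} Costa and Farber introduced the {\it critical dimension} $k$ and proved that the $k$-th Betti number exceeds all the others by a power of $n$. They also showed, as did Fowler \cite{Fow}, that the reduced rational homology vanishes below dimension $k$.

That vanishing theorem rests on Garland's spectral method, which does not detect torsion. For Linial--Meshulam--Wallach complexes the integral problem was solved in \cite{HKP}, \cite{LP}, \cite{NP}, using the independence of the top-dimensional faces. Much less was known for clique complexes. Kahle \cite{K14} found the sharp threshold, near $p=n^{-1/(d+1)}$, for the vanishing of $H_d(X(n,p);\mathbb Q)$. Its critical window was studied in \cite{RY}, and DeMarco, Hamm and Kahn \cite{DHK} treated $H_1(X(n,p);\Z/2)$. Over $\Z$, the best general result known to us needs $p$ above $n^{-1/(2d+1)}$, see \cite{K09}. Kahle conjectured \cite{K14}, \cite{Ksur} that for $k\ge3$ and $n^{-1/k+\eps}\le p\le n^{-1/(k+1)-\eps}$ the complex $X(n,p)$ is, with high probability, homotopy equivalent to a wedge of $k$-spheres.

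We prove three results. Firstly, the domination principle holds over $\Z$: the reduced homology below the critical dimension is zero, and the remaining torsion is small and has bounded exponent (Theorem \ref{thmdom}). Secondly, for arbitrary parameters under which the expected degree of a $d$-face tends to infinity, we determine the limiting probability that $H_d(Y;\Z)=0$. Near the threshold this group is free, with one generator for each isolated $d$-face (Theorem \ref{thmsharp}). Thirdly, Kahle's conjecture holds, and we find its exact range (Theorem \ref{thmflag}).

The proof adds vertices one at a time. The link of a new vertex is split into independent random parts. By induction on the dimension, the first part is acyclic enough to complete every $d$-face to a cycle. The other parts then kill a definite proportion of the $d$-dimensional homology, over any field.

Some ingredients are borrowed. Completing faces to cycles by a chain contraction is the method of cones of \cite{MW} and \cite{Gr}. Lowering a Betti number by sprinkling, and passing from fields to $\Z$ through a bound on the order of the torsion, are ideas from \cite{HKP}, \cite{NP}. Lemma \ref{lmsupp} is a randomised form of the lexicographic matching of \cite{K09}. Our short argument above the critical dimension refines that of \cite{CF3}, and is close to \cite{Fow}, \cite{OS}, \cite{Ko26}. For clique complexes we quote a collapsibility theorem of Malen \cite{Mal} and Newman \cite{New}.

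\section{The model}

Fix $r\ge0$ and let $\p=(p_0,\dots,p_r)\in[0,1]^{r+1}$, which may depend on $n$. Put $p_i=0$ for $i>r$. Declare each nonempty set $\sigma\subset[n]=\{1,\dots,n\}$ {\it open} with probability $p_{|\sigma|-1}$, independently. The random complex $Y$ consists of the sets all of whose nonempty subsets are open. Its law is the measure $\PP_{r,\p}$ of \cite{CF1}, \cite{CF3}.

Every complex contains the empty face. Chain complexes are augmented, and coefficients are integers unless another ring is shown. Thus $\rH_{-1}(Y)=0$ means that $Y$ has a vertex. We write $Y[A]$ for the subcomplex induced on a vertex set $A$. The {\it degree} of a $d$-face is the number of $(d+1)$-faces containing it, and a face of degree zero is {\it isolated}. The abbreviation a.a.s.\ means ``with probability tending to one as $n\to\infty$''.

A vertex $v\notin\rho$ {\it extends} a set $\rho$ if all subsets of $\rho\cup v$ containing $v$ are open. If $\rho\in Y$, this says that $\rho\cup v\in Y$. For $\rho\subset U$ and distinct vertices $v\notin U$, these events are independent of each other and of $Y[U]$.

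\section{Expected degrees and the critical dimension}

Define
$$\Lambda_j=n\prod_{i=0}^jp_i^{\binom ji},\qquad \Phi_j=\Lambda_0\Lambda_1\cdots\Lambda_j,\qquad \Phi_{-1}=1 .$$
A given vertex extends a given $j$-element set with probability $\Lambda_j/n$. So $\Lambda_{d+1}$ is essentially the expected degree of a $d$-face, and a given $d$-simplex lies in $Y$ with probability $\Phi_d/n^{d+1}$.

Suppose that $\Lambda_{d+1}>0$. For $j\le d$ the ratios $\Lambda_{j+1}/\Lambda_j=\prod_ip_{i+1}^{\binom ji}$ are at most $1$ and do not increase with $j$. Writing $\theta=\Lambda_{d+1}/\Lambda_d$, we get $\Lambda_d/\Lambda_0\ge\theta^d$. Hence
\begin{equation}\label{concave}
\Lambda_0\ge\Lambda_1\ge\dots\ge\Lambda_d\ge\Lambda_0^{1/(d+1)}\quad\mbox{whenever}\quad\Lambda_{d+1}\ge1 .
\end{equation}
If $\sigma\ne\sigma'$ are $d$-simplexes and $v\notin\sigma\cup\sigma'$, then
\begin{equation}\label{both}
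\PP(v\mbox{ extends both $\sigma$ and }\sigma')\le\theta\,\Lambda_{d+1}/n .
\end{equation}
Indeed, fix $u\in\sigma'\setminus\sigma$. The subsets of $\sigma'\cup v$ containing $u$ and $v$ do not lie in $\sigma\cup v$, and they are all open with probability $\theta$.

When $p_i=n^{-\alpha_i}$ we have $\Lambda_j=n^{1-\psi_j(\alpha)}$ and $\Phi_j=n^{\tau_j(\alpha)}$, where
$$\psi_j(\alpha)=\sum_{i=0}^j\binom ji\alpha_i,\qquad\tau_j(\alpha)=\sum_{i=0}^j\,[1-\psi_i(\alpha)].$$
Let $\D_k\subset\mathbb R_+^{r+1}$ be the domain $\psi_k<1<\psi_{k+1}$, the second inequality being omitted for $k=r$. Following \cite{CF3}, the critical dimension is $k$ if $\alpha=\alpha(n)$ converges to a point $\alpha_*\in\D_k$.

\begin{example}
The $r$-skeleton of $X(n,p)$ corresponds to $\p=(1,p,1,\dots,1)$. Here $\Lambda_j=np^j$, and $\D_k$ corresponds to $1/(k+1)<\alpha_1<1/k$ for $1\le k<r$. The Linial--Meshulam--Wallach complex of dimension $d+1$ corresponds to $\p=(1,\dots,1,p)$. Here $\Lambda_0=\dots=\Lambda_d=n$ and $\Lambda_{d+1}=np$.
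\end{example}

\section{The integral domination principle}

In this section we state the main results. For $k<r$ put
$$\gamma(\alpha)=k+3-\sum_{i=0}^{k+1}\binom{k+3}{i+1}\alpha_i ,$$
and for $k=r$ put $\gamma=-\infty$. The expected number of copies in $Y$ of the boundary of a $(k+2)$-simplex has order $n^{\gamma(\alpha)}$.

\begin{theorem}\label{thmdom}
Let $p_i=n^{-\alpha_i}$, where $\alpha(n)\to\alpha_*\in\D_k$ and $0\le k\le r$. There is an integer $m\ge1$, depending only on $\alpha_*$, such that the following hold a.a.s.
\begin{enumerate}
\item $\rH_j(Y;\Z)=0$ for all $j<k$. If $k\ge3$, then $Y$ is $(k-1)$-connected.
\item $\rH_k(Y;\Z)\cong\Z^{b}\oplus T$, where $T$ is finite and $b=(1+o(1))\,n^{\tau_k(\alpha)}/(k+1)!$. The group
$$G=T\oplus\bigoplus_{j>k}H_j(Y;\Z)$$
is generated by at most $n^{\gamma(\alpha)}\log n$ elements, and its torsion is annihilated by $m$.
\item If $k\ge3$ and $\gamma(\alpha_*)<0$, then $Y$ is homotopy equivalent to a wedge of $k$-spheres.
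\end{enumerate}
\end{theorem}

\begin{remark}
The formula for $b$ is part of the domination theorem of \cite{CF3}, and we quote it from there. That theorem also gives $b_j=O(n^{-e}b_k)$ for the rational Betti numbers with $j\ne k$, where $e=\min\{1-\psi_k,\psi_{k+1}-1\}$. Since $\gamma\le\tau_k-2(\psi_{k+1}-1)$, Theorem \ref{thmdom} gives $b_j=O(n^{-2e}\log n)\,b_k$ for the reduced Betti numbers over all fields at once. The main new assertion is statement 1. The group $T$ can be nonzero, see Example \ref{extors}.
\end{remark}

The next theorem also covers the boundaries between the domains $\D_k$, and it does not assume that the exponents converge. Let $I_d$ be the number of isolated $d$-faces of $Y$.

\begin{theorem}\label{thmsharp}
Fix $d\ge1$, and let $\p=\p(n)$ be any multi-parameter with $\Lambda_{d+1}\to\infty$. Put
$$\nu=\frac{\Phi_d}{(d+1)!}\,e^{-\Lambda_{d+1}} .$$
\begin{enumerate}
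\item A.a.s.\ $\rH_j(Y;\Z)=0$ for all $j<d$.
\item Suppose that, for some fixed $\delta>0$,
\begin{equation}\label{range}
\Lambda_{d+1}\ge(1+\delta)\log\Phi_{d-1}.
\end{equation}
Then a.a.s.\ $H_d(Y;\Z)\cong\Z^{I_d}$. If in addition $d\ge2$, then $Y$ is a.a.s.\ simply connected.
\item We have
$$\PP\big(H_d(Y;\Z)=0\big)=e^{-\nu}+o(1).$$
If $\nu\to\nu_*<\infty$, then $I_d$ converges in law to a Poisson variable with mean $\nu_*$.
\end{enumerate}
\end{theorem}

\begin{remark}\label{rmkrange}
By (\ref{concave}) and $\Phi_{d-1}\le\Lambda_0^d$, we have $\log\Phi_d\ge(1+\frac1{d(d+1)})\log\Phi_{d-1}$. So (\ref{range}) holds, for a suitable $\delta$ and large $n$, whenever $\nu$ is bounded. Thus statement 2 applies throughout the critical window and some way below it. For Linial--Meshulam--Wallach complexes the threshold is due to \cite{LP} and \cite{NP}, where it is proved in hitting time form.
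\end{remark}

\begin{theorem}\label{thmflag}
Let $k\ge3$ and $X=X(n,p)$, where $np^k\to\infty$ and $np^{k+1}\to0$. The probability that $X$ is homotopy equivalent to a wedge of $k$-spheres is
$$\exp\Big(-\frac{1}{k!}\,n^kp^{\binom k2}e^{-np^k}\Big)+o(1).$$
In particular, this event holds a.a.s.\ if and only if
\begin{equation}\label{flagthr}
np^k-\frac{k+1}2\log n-\frac{k-1}2\log\log n\to\infty .
\end{equation}
If $np^k\ge(\frac{k+1}2-\frac1k+\delta)\log n$ for a fixed $\delta>0$, then $X$ is a.a.s.\ homotopy equivalent to a wedge of $k$-spheres and $I_{k-1}$ spheres of dimension $k-1$.
\end{theorem}

This contains Kahle's conjecture. The condition $np^{k+1}\to0$ is sharp as well: when $np^{k+1}$ is a small positive constant, $H_{k+1}(X)\ne0$ with probability bounded away from zero \cite{New}.

Theorems \ref{thmsharp}, \ref{thmdom} and \ref{thmflag} are proved in \S\ref{secsharp}, \S\ref{secabove} and \S\ref{secflag} respectively.

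\section{The rank of a random set of faces}\label{secrank}

In this section $d\ge0$, $D\ge1$, and $K$ is a fixed finite complex in which every $d$-face has degree at least $D$. We are given a vector space $V$ over a field and a homomorphism $\pi:C_d(K)\to V$ which vanishes on boundaries and whose image spans $V$. Orient the faces arbitrarily.

\begin{lemma}\label{lmsupp}
At least $\frac D{d+1}\dim V$ of the $d$-faces $\sigma$ of $K$ satisfy $\pi(\sigma)\ne0$.
\end{lemma}

\begin{proof}
Order the vertices uniformly at random. Call a $d$-face $\sigma$ {\it leading} if no vertex of its link precedes all vertices of $\sigma$. This has probability $(d+1)/(d+1+\deg\sigma)\le(d+1)/D$.

If a vertex $v$ of the link does precede all vertices of $\sigma$, the relation $\pi(\partial(\sigma\cup v))=0$ expresses $\pi(\sigma)$ through faces whose first vertex is $v$. By induction on the position of the first vertex, the images of the leading faces span $V$. So at least $\dim V$ leading faces have nonzero image. Now take expectations.
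\end{proof}

A {\it marking with rates} $s_1,\dots,s_{d+1}$ is a random family of vertex sets which contains each $i$-element set with probability $s_i$, independently. A $d$-face is {\it marked at} its vertex $v$ if all its subsets containing $v$ are marked.

\begin{lemma}\label{lmrank}
Take two independent markings with the same positive rates $s_i$, and put
$$q=\prod_{i=1}^{d+1}s_i^{\binom{d+1}i},\qquad\vartheta=\prod_{i=1}^{d+1}s_i^{\binom d{i-1}} .$$
Let $\mathcal S$ be the set of $d$-faces of $K$ each of whose nonempty subsets belongs to at least one of the markings. If $\vartheta\le1/D$, then
$$\E\dim{\rm span}\,\pi(\mathcal S)\ \ge\ \frac{Dq}{2(d+1)}\dim V .$$
\end{lemma}

\begin{proof}
Denote the left side by $R$. Let $V'$ be the span of the images of the $d$-faces which are marked at some vertex in the first marking.

Given the first marking, choose a basis of $V'$ among these images. Let $\sigma$ be one of the chosen faces, marked at $v$. It belongs to $\mathcal S$ if the second marking contains all nonempty subsets of $\sigma\setminus v$, and this has probability $q/\vartheta$. Hence
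\begin{equation}\label{rank1}
R\ge Dq\,\E\dim V'.
\end{equation}

Next we use the first marking only. Let $\mathcal S_1\subset\mathcal S$ be the set of $d$-faces all of whose nonempty subsets are marked. For a $d$-face $\sigma$, let $V_\sigma$ be spanned by the vectors $\pi(\sigma')$, where $\sigma'\ne\sigma$ and every subset of $\sigma'$ not contained in $\sigma$ is marked. Such a face $\sigma'$ is marked at any vertex of $\sigma'\setminus\sigma$. Therefore
$$\pi(\mathcal S_1\setminus\{\sigma\})\subset V_\sigma\subset V'.$$
By the first inclusion, the vectors $\pi(\sigma)$ with $\sigma\in\mathcal S_1$ and $\pi(\sigma)\notin V_\sigma$ are linearly independent. The space $V_\sigma$ is independent of the event $\sigma\in\mathcal S_1$, which has probability $q$. Using the second inclusion, and Lemma \ref{lmsupp} for $V/V'$, we obtain
\begin{equation}\label{rank2}
R\ge q\sum_\sigma\PP(\pi(\sigma)\notin V_\sigma)\ge q\,\E\,\#\{\sigma:\pi(\sigma)\notin V'\}\ge\frac{Dq}{d+1}\,\E\dim(V/V').
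\end{equation}
Adding (\ref{rank1}) and (\ref{rank2}) proves the lemma.
\end{proof}

\section{Vanishing of integral homology}\label{secvan}

The following estimate is uniform in $\p$, which allows us to apply it to links.

\begin{proposition}\label{propmain}
Let $d\ge-1$ and $0<\eps<1$. For all $n\ge n_0(d,\eps)$ the following holds. If $\p$ and $\mu$ satisfy
\begin{equation}\label{hyp}
\eps\log n\le\mu\le\eps^{-1}\log n,\qquad\Lambda_{d+1}\ge\mu,\qquad\Lambda_d\ge n^\eps
\end{equation}
(the last condition being omitted for $d=-1$), then
$$\PP\big(\rH_d(Y;\Z)\ne0\big)\le\Phi_d\,e^{-(1-\eps)\mu}.$$
\end{proposition}

Taking $\mu=\eps^{-1}\log n$ and using $\Phi_d\le n^{d+1}$ gives the following.

\begin{corollary}\label{corvan}
If $0<\eps\le1/(d+3)$, $\Lambda_d\ge n^\eps$ and $\Lambda_{d+1}\ge\eps^{-1}\log n$, then $\rH_d(Y;\Z)=0$, a.a.s.
\end{corollary}

We prove Proposition \ref{propmain} by induction on $d$. For $d=-1$ it says no more than $(1-p_0)^n\le e^{-\Lambda_0}$. Let $d\ge0$, and assume the proposition in all lower dimensions.

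Decreasing $p_{d+1}$ does not change the $d$-skeleton and can only enlarge $\rH_d$. So for the rest of this section we assume (\ref{hyp}) with $\Lambda_{d+1}=\mu$. We also replace $Y$ by its $(d+1)$-skeleton. All estimates are for $n$ large in terms of $d$ and $\eps$. Note that $\theta=\mu/\Lambda_d\to0$ and $\Phi_{d-1}\ge1$.

Put $\eta=\eps/2^{d+5}$. Fix disjoint sets $B_0,\dots,B_{d+1}\subset[n]$, each of size $2\ell$, where $\ell=\lfloor\eta n/(2d+4)\rfloor$. Let $W$ be the complement of their union, so that $|W|\ge(1-\eta)n$. Put
$$\xi=\frac{\eta^{2^{d+1}-1}}{4(d+1)}\cdot\frac{D\mu}n ,$$
where the integer $D=D(d,\eps)$ is chosen so large that
\begin{equation}\label{choiceD}
\xi\ell\ge\mu+(2d+4)\log n .
\end{equation}
This is possible because $\mu\ge\eps\log n$.

A $d$-face of $Y$ is {\it light} if at most $D$ vertices of $W$ extend it. For a given $d$-face this has conditional probability at most $(D+1)\mu^D(1-\mu/n)^{|W|-d-1-D}$. Hence
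\begin{equation}\label{light}
\E\,\#\{\mbox{light faces}\}\le\Phi_d\,e^{-(1-2\eta)\mu}.
\end{equation}
Let $K\subset Y$ consist of the faces which contain no light face. For $A\supset W$, the complex $K[A]$ is determined by $Y[A]$.

Take a marking of $[n]$ with rates $(1-2\eta)p_i$, $1\le i\le d+1$, independent of $Y$. For $\rho\in Y$ with $|\rho|\le d$, including $\rho=\emptyset$, let $M_\rho$ be the complex of all $\kappa\subset W\setminus\rho$ such that
$$|\rho\cup\kappa|\le d+1,\quad\rho\cup\kappa\in Y,\quad\mbox{and every subset of $\rho\cup\kappa$ meeting $\kappa$ is marked.}$$
Observe that $M_\rho\subset M_{\rho'}$ for $\rho'\subset\rho$. For $A\supset W$, call the marking {\it good for $A$} if
\begin{itemize}
\item[(G1)] $\rH_j(M_\rho)=0$ for all $\rho\in Y[A]$ with $|\rho|\le d$ and all $j\le d-1-|\rho|$;
\item[(G2)] no light face of $Y[A]$ is marked at any of its vertices.
\end{itemize}
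This depends only on $Y[A]$ and on the marks of subsets of $A$. A marking which is good for $[n]$ is good for every such $A$.

\begin{lemma}\label{lmgood}
The marking fails to be good for $[n]$ with probability at most $\Phi_{d-1}e^{-(1-\eps/3)\mu}$.
\end{lemma}

\begin{proof}
Fix $\rho$ with $|\rho|=s\le d$ and condition on $\rho\in Y$. Call a nonempty set $\kappa\subset W\setminus\rho$ {\it usable} if $\kappa\cup\beta$ is open and marked for every $\beta\subset\rho$. These events are independent, and $M_\rho$ consists of the sets all of whose nonempty subsets are usable. So $M_\rho$ is a multi-parameter random complex on $n'=|W\setminus\rho|$ vertices.

A vertex $v$ extends an $i$-element set $\kappa$ in this complex when $v\cup\beta$ is open and marked for all $2^{s+i}$ sets $\beta\subset\rho\cup\kappa$. By Pascal's rule $\prod_\beta p_{|\beta|}\,p_{|\beta|+1}=\Lambda_{s+i+1}/n$. Hence the expected degrees of $M_\rho$ are
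$$\Lambda'_i=\frac{n'}n(1-2\eta)^{2^{s+i}}\Lambda_{s+i+1},\qquad s+i\le d .$$
They satisfy $(1-\eps/8)\Lambda_{s+i+1}\le\Lambda_i'\le\Lambda_{s+i+1}$.

For $-1\le j\le d-1-s$ we may therefore apply Proposition \ref{propmain} to $M_\rho$ in dimension $j$, with $\eps/8$ and $(1-\eps/8)\mu$ in place of $\eps$ and $\mu$. It gives
$$\PP(\rH_j(M_\rho)\ne0\mid\rho\in Y)\le\Lambda_{s+1}\cdots\Lambda_d\,e^{-(1-\eps/4)\mu}.$$
The expected number of faces $\rho$ of size $s$ is at most $\Phi_{s-1}$, and
$$\Phi_{s-1}\Lambda_{s+1}\cdots\Lambda_d=\Phi_d/\Lambda_s\le\Phi_{d-1}.$$
So (G1) fails with probability at most $(d+1)^2\Phi_{d-1}e^{-(1-\eps/4)\mu}$.

A given $d$-face is marked at a given vertex with probability at most $\theta$, and $\theta\Phi_d=\mu\Phi_{d-1}$. By (\ref{light}), condition (G2) fails with probability at most $(d+1)\mu\Phi_{d-1}e^{-(1-2\eta)\mu}$. Since $\mu\ge\eps\log n$, the sum of the two bounds is as required.
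\end{proof}

\begin{lemma}\label{lmcone}
Suppose that the marking is good for $A$. Then there is a homomorphism $z:C_d(Y[A])\to Z_d(Y[A])$ which is the identity on cycles and has the following property. For each $d$-face $\sigma$, the chain $z(\sigma)-\sigma$ lies in $K[A]$ and is supported on faces $\rho\cup\kappa$ with $\rho\subsetneq\sigma$ and $\kappa\in M_\rho$.
\end{lemma}

\begin{proof}
Take a disjoint copy $W'$ of $W$, and write $\kappa'$ for the copy of $\kappa\subset W$. For $\beta\in Y[A]$ with $|\beta|\le d$ put
$$J_\beta=\{\rho\sqcup\kappa':\ \rho\subset\beta,\ \kappa\in M_\rho\}.$$
This is a simplicial complex which contains $\beta$ and increases with $\beta$. Filter its chain complex by $|\rho|$. The successive quotients are direct sums of the chain complexes of the $M_\rho$, shifted up by $|\rho|$. So (G1) gives $\rH_j(J_\beta)=0$ for $j\le d-1$.

By induction on $|\beta|$ we choose chains $h(\beta)\in C_{|\beta|}(J_\beta)$, extending $h$ linearly, such that
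$$\partial h(\beta)=\beta-h(\partial\beta).$$
This is possible because the right side is a cycle of $J_\beta$ of dimension at most $d-1$.

Let $\phi$ be the simplicial map $\rho\sqcup\kappa'\mapsto\rho\cup\kappa$ from $\bigcup_\beta J_\beta$ to $Y[A]$. Put $z(\sigma)=\sigma-\phi h(\partial\sigma)$. Then $\partial z(\sigma)=0$, and $z$ fixes every cycle. Each face in $\phi h(\partial\sigma)$ has the form $\rho\cup\kappa$ with $\rho\subsetneq\sigma$ and $\emptyset\ne\kappa\in M_\rho$. It is marked at every vertex of $\kappa$, so by (G2) it is not light.
\end{proof}

Let $\mathcal E$ be the event that for every $d$-face $\sigma$ of $K$ there are at least $D$ vertices $v\in W\setminus\sigma$ with $\sigma\cup v\in K$.

\begin{lemma}\label{lmkill}
With probability at least $1-\Phi_{d-1}e^{-(1-\eps/2)\mu}$ both of the following hold.
\begin{itemize}
\item[(a)] For every $d$-face $\sigma$ of $Y$ there is $c\in C_d(K)$ with $\partial c=\partial\sigma$.
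\item[(b)] If $\mathcal E$ occurs, then every integral $d$-cycle of $K$ bounds in $Y$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $A_i=[n]\setminus B_i$. For $A\supset W$ let $g_A$ be the conditional probability, given $Y[A]$, that the marking is good for $A$. By Lemma \ref{lmgood} and the Markov inequality,
\begin{equation}\label{markov}
\PP(g_A<1/2)\le2\Phi_{d-1}e^{-(1-\eps/3)\mu}.
\end{equation}

Fix $i$ and write $A=A_i$. Condition on a value of $Y[A]$ for which $g_A\ge1/2$ and every $d$-face of $K[A]$ has degree at least $D$ in $K[A]$. We claim that, with conditional probability at least $1-e^{-\mu}$, every $d$-cycle of $K[A]$ bounds in $Y$.

List $B_i=\{w_1,\dots,w_{2\ell}\}$ and put $Y_t=Y[A\cup\{w_1,\dots,w_t\}]$. Let $Q_t$ be the image of $\rH_d(K[A])$ in $\rH_d(Y_t)$. Then $Q_{t+1}$ is a quotient of $Q_t$, and each $Q_t$ is generated by at most $n^{d+1}$ elements. We first show that, for every field $\F$,
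\begin{equation}\label{decay}
\E\big[\dim(Q_{t+1}\otimes\F)\,\big|\,Y_t\big]\le(1-\xi)\dim(Q_t\otimes\F).
\end{equation}

Write $w=w_{t+1}$. Independently of $Y_t$, the set $\rho\cup w$ is open with probability $p_{|\rho|}$, for each $\rho\subset A$. Take three independent markings of $A$, with rates $(1-2\eta)p_j$, $\eta p_j$ and $\eta p_j$, where $1\le j\le d+1$. The rates add up to $p_j$. So we can couple the markings with $Y$ in such a way that $\rho\cup w$ is open whenever $\rho$ belongs to one of them, keeping them independent of $Y_t$ and of the state of the singleton $w$.

With probability at least $p_0/2$, the vertex $w$ is open and the first marking is good for $A$. Condition on the first marking and on this event, and let $z$ be given by Lemma \ref{lmcone}. For a $d$-face $\sigma$ of $K[A]$, the chain $z(\sigma)$ is a cycle of $K[A]$. Let $\pi(\sigma)$ be its class in $V=Q_t\otimes\F$. Since $z$ fixes cycles, $\pi$ vanishes on boundaries and its image spans $V$.

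Apply Lemma \ref{lmrank} to $K[A]$ and the other two markings. Here
$$\vartheta\le\theta\le1/D,\qquad p_0q=\eta^{2^{d+1}-1}\mu/n .$$
Let $\sigma\in\mathcal S$, and let $\rho\cup\kappa$ be a face of $z(\sigma)-\sigma$. The subsets of $\rho\cup\kappa$ meeting $\kappa$ belong to the first marking. Its other nonempty subsets lie in $\sigma$, so they belong to the second or the third. Thus the whole cycle $z(\sigma)$ lies in the link of $w$, and it bounds in $Y_{t+1}$. Consequently $\pi(\mathcal S)$ maps to zero in $Q_{t+1}\otimes\F$. The expected drop in dimension is at least
$$\frac{p_0}2\cdot\frac{Dq}{2(d+1)}\dim V=\xi\dim V,$$
which proves (\ref{decay}).

By (\ref{decay}) with $\F=\mathbb Q$, the group $Q_\ell$ is infinite with probability at most $n^{d+1}e^{-\xi\ell}$. Condition on a value of $Y_\ell$ for which it is finite. Then $Q_\ell$ lies in the torsion subgroup of $\rH_d(Y_\ell)$. The order of that subgroup is the greatest common divisor of the nonzero minors of maximal size of the matrix of $\partial_{d+1}$. By Hadamard's inequality it is at most $(d+2)^{n^{d+1}/2}$. So at most $n^{d+2}$ primes divide $|Q_\ell|$.

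If $Q_{2\ell}\ne0$, then $Q_{2\ell}\otimes\F\ne0$ for the prime field $\F$ of one of these characteristics. Apply (\ref{decay}) to each of these fields during the remaining $\ell$ steps. Altogether, by (\ref{choiceD}),
$$\PP(Q_{2\ell}\ne0\mid Y[A])\le(1+n^{d+2})\,n^{d+1}e^{-\xi\ell}\le e^{-\mu}.$$
This proves the claim.

The event $\mathcal E$ implies the degree condition for every $K[A_i]$. By (\ref{markov}) and the claim, outside an event of probability
$$2(d+3)\Phi_{d-1}e^{-(1-\eps/3)\mu}+(d+2)e^{-\mu}\le\Phi_{d-1}e^{-(1-\eps/2)\mu}$$
two things are true. Some marking is good for $[n]$. Moreover, if $\mathcal E$ occurs, then for each $i$ all $d$-cycles of $K[A_i]$ bound in $Y$.

Let $z$ come from a marking which is good for $[n]$. Then (a) holds with $c=\sigma-z(\sigma)$. Every $d$-cycle of $K$ is an integral combination of the cycles $z(\sigma)$ with $\sigma\in K$, and $z(\sigma)$ lies in $K[\sigma\cup W]$. The $d+1$ vertices of $\sigma$ miss one of the $d+2$ sets $B_i$, so $z(\sigma)$ is a cycle of some $K[A_i]$. This gives (b).
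\end{proof}

\begin{proof}[Proof of Proposition \ref{propmain}]
If there are no light faces, then $K=Y$ and $\mathcal E$ occurs. By (\ref{light}) and Lemma \ref{lmkill},
$$\PP(\rH_d(Y)\ne0)\le\Phi_de^{-(1-2\eta)\mu}+\Phi_{d-1}e^{-(1-\eps/2)\mu}\le\Phi_de^{-(1-\eps)\mu}.$$
This completes the induction.
\end{proof}

\section{Proof of Theorem \ref{thmsharp}}\label{secsharp}

We first reduce to the case $p_0=1$. The number $N$ of open vertices is binomial with mean $\Lambda_0\to\infty$, so a.a.s.\ $|N/\Lambda_0-1|\le\Lambda_0^{-1/3}$. Conditioning on the set of open vertices gives the model on $N$ vertices with $p_0=1$, in which every $\Lambda_j$ is multiplied by $N/\Lambda_0$. This preserves the hypotheses, with $\delta/2$ in place of $\delta$. If $\Lambda_{d+1}\le\Lambda_0^{1/4}$, it multiplies $\nu$ by $1+o(1)$. Otherwise $\nu=o(1)$ both before and after conditioning.

So assume that $p_0=1$. By (\ref{concave}),
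$$\Lambda_d\ge n^{1/(d+1)},\qquad n\le\Phi_{d-1}\le n^d,\qquad\Phi_d\le\Phi_{d-1}^2 .$$
Statement 1 now follows from Corollary \ref{corvan}. We pass to subsequences freely below.

\medskip\noindent{\bf The group $H_d$ under condition (\ref{range}).}
Fix $0<\eps\le1/(2d+4)$ with $(1-\eps)(1+\delta/2)>1$. If $\Lambda_{d+1}\ge\eps^{-1}\log n$, then a.a.s.\ $H_d(Y)=0$ by Corollary \ref{corvan}, and $\E I_d\le n^{d+1}e^{-\Lambda_{d+1}/2}\to0$. Otherwise (\ref{hyp}) holds with $\mu=\Lambda_{d+1}$, and we use the notation of \S\ref{secvan}. By (\ref{range}), the quantity $\Phi_{d-1}e^{-(1-\eps/2)\mu}$ is at most a fixed negative power of $n$. So both conclusions of Lemma \ref{lmkill} hold a.a.s.

We show that a.a.s.\ there is no configuration of the following kind: a $d$-face $\sigma_0$, two vertices $u,u'$ extending it (possibly equal), and two distinct light faces $\sigma\subset\sigma_0\cup u$ and $\sigma'\subset\sigma_0\cup u'$.

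Put $U=\sigma_0\cup u\cup u'$. By (\ref{both}), each vertex of $W\setminus U$ extends at least one of $\sigma,\sigma'$ with probability between $(2-\theta)\mu/n$ and $2\mu/n$. These events are independent of each other and of $Y[U]$. If both faces are light, at most $2D$ of them occur, which has probability at most $e^{-(2-3\eta)\mu}$. The expected number of configurations is therefore
$$O(\mu^2)\,\Phi_d\,e^{-(2-3\eta)\mu}\le O(\mu^2)\big(\Phi_{d-1}e^{-(1-\eps/2)\mu}\big)^2\to0 .$$

Suppose that there is no such configuration. Then every $(d+1)$-face contains at most one light face. Also, among the $(d+1)$-faces containing a given $d$-face of $K$, at most one lies outside $K$. A $d$-face of $K$ is extended by at least $D+1$ vertices of $W$, so $\mathcal E$ occurs.

Boundaries have zero coefficients on isolated faces. Reading off these coefficients therefore defines a homomorphism $H_d(Y)\to\Z^{I_d}$. Isolated faces are light, so this map is onto by Lemma \ref{lmkill}(a).

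Now let a cycle have zero coefficients on all isolated faces. Each light face in its support lies in a $(d+1)$-face whose other $d$-faces are not light. Subtracting multiples of the boundaries of these $(d+1)$-faces, we obtain a homologous cycle in $K$. It bounds by Lemma \ref{lmkill}(b). Thus $H_d(Y)\cong\Z^{I_d}$.

\medskip\noindent{\bf The fundamental group.}
Let $d\ge2$, assume (\ref{range}), and now put $\mu=(1+\delta/2)\log\Phi_1$. For large $n$ we have $\Lambda_3\ge(1+\delta)\log\Phi_1$, by (\ref{range}) if $d=2$ and by (\ref{concave}) if $d>2$.

Fix a vertex $o$. For $v\ne o$ let $\Gamma_v$ be the graph on the common neighbours of $o$ and $v$ in which $w,w'$ are adjacent when $oww'$ and $vww'$ are triangles of $Y$. This is a multi-parameter complex on $n-2$ vertices with parameters $(p_1^2,\,p_1p_2^2)$. We have
$$(n-2)p_1^2\ge\Lambda_2/2\ge n^{1/4},\qquad(n-2)p_1^3p_2^2\ge(1-2/n)\Lambda_3\ge\mu .$$
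Apply Proposition \ref{propmain} in dimension $0$ with a sufficiently small $\eps$. The expected number of $v$ for which $\Gamma_v$ is empty or disconnected is at most $n^2p_1^2e^{-(1-\eps)\mu}\le\Phi_1e^{-(1-\eps)\mu}\to0$.

Moreover, a.a.s.\ every edge $uv$ has a vertex $w\notin\{o,u,v\}$ with $uvw\in Y$ and $ow\in Y$. Indeed, each $w$ works independently with probability at least $p_1^3p_2\ge\Lambda_3/n$. So the expected number of edges without such a vertex is at most $\Phi_1e^{-\mu}\to0$.

For $v\ne o$ let $P_v$ be the path $(o,w,v)$ with $w\in\Gamma_v$. As $\Gamma_v$ is connected, its homotopy class does not depend on $w$. Let $P_o$ be the constant path. For each edge $uv$, the triangle $uvw$ found above shows that $P_u$ followed by $uv$ is homotopic to $P_v$. Hence every edge loop at $o$ is null-homotopic. This completes the proof of statement 2.

\medskip\noindent{\bf The number of isolated faces.}
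Write $\Lambda=\Lambda_{d+1}$ and assume that $\nu\to\nu_*\in[0,\infty]$. If $\Lambda\ge(2d+4)\log n$, then $\nu_*=0$, and we have seen that $H_d(Y)=0$ and $I_d=0$ a.a.s. So let $\Lambda<(2d+4)\log n$. We claim that for each fixed $s\ge1$,
\begin{equation}\label{moments}
\E\,I_d(I_d-1)\cdots(I_d-s+1)=(1+o(1))\,\nu^s .
\end{equation}

Take distinct $d$-simplexes $\sigma_1,\dots,\sigma_s$ with union $U$. By (\ref{both}), a vertex outside $U$ extends one of them with probability $(s-O(\theta))\Lambda/n$. Since $\theta\Lambda\to0$, the probability that no such vertex exists is $(1+o(1))e^{-s\Lambda}$, independently of $Y[U]$.

The expected number of pairwise disjoint $s$-tuples in $Y$ is $(1+o(1))(\Phi_d/(d+1)!)^s$. Given such a tuple, a vertex of $U$ extends one of its members with probability $O(\Lambda/n)$. So these tuples contribute $(1+o(1))\nu^s$ to (\ref{moments}).

For the other tuples, reveal the simplexes in order. A simplex with $j$ vertices in the union of the earlier ones contributes a factor $O(\Lambda_j\cdots\Lambda_d)$ to the expected number of tuples, an empty product being $1$. This factor is $O(\Phi_d)$ always, and it is $O(\Phi_d/n)$ when $j\ge1$. So these tuples contribute $O(\nu^s/n)$, and (\ref{moments}) follows.

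If $\nu_*<\infty$, then (\ref{moments}) gives the Poisson limit. Remark \ref{rmkrange} and statement 2 then give $\PP(H_d(Y)=0)\to e^{-\nu_*}$.

If $\nu_*=\infty$, then $I_d\to\infty$ in probability, by the Chebyshev inequality. Form $Y'$ from the $d$-skeleton of $Y$ by deleting each $d$-face independently with probability $1/2$. This is the model with $p_d/2$ in place of $p_d$, so a.a.s.\ $\rH_{d-1}(Y')=0$ by Corollary \ref{corvan}. Also, a.a.s.\ some isolated face $\sigma$ of $Y$ is deleted. Choose $c\in C_d(Y')$ with $\partial c=\partial\sigma$. The cycle $\sigma-c$ has coefficient $1$ on an isolated face, so it does not bound in $Y$. Thus $H_d(Y)\ne0$ a.a.s., and statement 3 is proved. \qed

\section{Cycles and torsion above the critical dimension}\label{secabove}

\begin{proof}[Proof of Theorem \ref{thmdom}]
There is $c>0$, depending only on $\alpha_*$, such that $\Lambda_k\ge n^c$ and $\Lambda_{k+1}\le n^{-c}$ for large $n$. Corollary \ref{corvan} gives $\rH_j(Y)=0$ for $0\le j<k$, and $Y$ a.a.s.\ has a vertex. If $k\ge3$, then $Y$ is simply connected by Theorem \ref{thmsharp} with $d=2$, a fact also proved in \cite{CF3}. The Hurewicz theorem now gives statement 1.

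In statement 2 we may assume that $k<r$, since otherwise $G=0$. A pure $(k+1)$-dimensional complex $S$ is {\it strongly connected} if any two of its $(k+1)$-faces are joined by a sequence of such faces in which consecutive members share a $k$-face. The vertices of such a complex can be ordered so that the first $k+1$ span a face, and each later vertex spans a face with $k+1$ earlier ones. Count each face at its last vertex. If $S$ has $s$ vertices, the expected number of its copies in $Y$ is then at most
\begin{equation}\label{strong}
\Phi_k\,\Lambda_{k+1}^{\,s-k-1}.
\end{equation}
This tends to zero for a suitable constant $s=s_0$. A larger strongly connected complex contains one with exactly $s_0$ vertices. So a.a.s.\ all strongly connected $(k+1)$-dimensional subcomplexes of $Y$ have fewer than $s_0$ vertices.

Suppose in addition that $S$ is the support of a nonzero $(k+1)$-cycle modulo some prime. Then each of its $k$-faces lies in at least two $(k+1)$-faces, and $s\ge k+3$. Let $v$ be the last vertex and $\sigma\cup v$ a $(k+1)$-face. For every $\beta\subset\sigma$ the set $\beta\cup v$ is a face. For every $\beta\subsetneq\sigma$ there is also a face $\beta\cup v\cup u$ with $u\notin\sigma\cup v$. So $v$ lies in at least $\binom{k+1}i+\binom{k+1}{i-1}=\binom{k+2}i$ faces of dimension $i$, for $0\le i\le k+1$. Using this for the last factor in (\ref{strong}), we bound the expected number of copies of $S$ by
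\begin{equation}\label{gam}
\Phi_k\Lambda_{k+1}\cdot n\prod_{i=0}^{k+1}p_i^{\binom{k+2}i}=n^{\gamma(\alpha)}.
\end{equation}

By a {\it cluster} we mean a strongly connected component of the $(k+1)$-faces of $Y$, together with all faces of $Y$ that contain one of its members. The complex $C_r(Y)\to\dots\to C_{k+1}(Y)\to C_k(Y)$ is a direct sum of one piece for each cluster and of the free group on the isolated $k$-faces. The group $T$ is the torsion subgroup of the cokernel of $\partial_{k+1}$. Hence $G$ is a direct sum of groups indexed by the clusters. Each cluster has fewer than $s_0$ vertices, so these groups come from a finite list. This gives the integer $m$.

If a cluster carries no nonzero $(k+1)$-cycle modulo any prime, then it has dimension $k+1$ and its boundary map is split injective. Such a cluster contributes nothing to $G$. Every other cluster contains a complex $S$ to which (\ref{gam}) applies, and there are finitely many types of $S$. The Markov inequality now bounds the number of generators of $G$, and statement 2 follows.

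If $\gamma(\alpha_*)<0$, then $G=0$ a.a.s. A simply connected complex whose reduced homology is free and concentrated in dimension $k$ is homotopy equivalent to a wedge of $k$-spheres. This gives statement 3.
\end{proof}

The following example shows that torsion can occur in the critical dimension itself. Related phenomena were found by Kogan \cite{Ko24}.

\begin{example}\label{extors}
Let $k\ge3$ and $r=k+1$. Take $\alpha_1=1/(k+1)$, $\alpha_{k+1}=\delta>0$, and all other $\alpha_i=0$. Then $\alpha\in\D_k$. Applying the one-point suspension $k-1$ times to the six-vertex projective plane gives a $(k+1)$-dimensional complex $Z$ on $k+5$ vertices with $H_k(Z)=\Z/2$. Let $f$ be its number of $(k+1)$-faces.

Since $1/(k+1)<2/(k+4)$, the graph of $Y$ a.a.s.\ contains $n^c$ disjoint cliques of size $k+5$, for some $c=c(k)>0$. To see this, split $[n]$ into $2n^c$ equal parts and apply the threshold for cliques in each part. Also, a.a.s.\ no $k+1$ vertices have more than $\log n$ common neighbours.

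Condition on such a graph. For each of these cliques, consider the event that the $(k+1)$-faces of $Y$ having at least $k+1$ vertices in it are exactly those of a fixed copy of $Z$ in the clique. These events are independent, and each has probability $(1-o(1))n^{-\delta f}$. If $\delta<c/f$, one of them occurs a.a.s. The cokernel of $\partial_{k+1}$ for $Z$ is then a direct summand of the cokernel for $Y$. So $H_k(Y)$ has $2$-torsion, a.a.s.
\end{example}

\section{Random clique complexes}\label{secflag}

We use the following result. It was proved by Malen \cite{Mal} for $p=n^{-\alpha}$ with $\alpha>1/(k+1)$, and in this form by Newman.

\begin{theorem}[Newman {\cite[\S2]{New}}]\label{thmnew}
If $k\ge1$ and $np^{k+1}\to0$, then $X(n,p)$ a.a.s.\ collapses onto a complex of dimension at most $k$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thmflag}]
By Theorem \ref{thmnew}, a.a.s.\ $H_k(X)$ is free and $H_j(X)=0$ for $j>k$. Apply Theorem \ref{thmsharp} with $d=k-1\ge2$ to the $k$-skeleton of $X$. Writing $\Lambda=np^k$, we have
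$$\nu=\frac1{k!}\,n^kp^{\binom k2}e^{-\Lambda}=\frac1{k!}\,n^{\frac{k+1}2}\Lambda^{\frac{k-1}2}e^{-\Lambda},$$
$$\log\Phi_{k-2}=\Big(\frac{k+1}2-\frac1k\Big)\log n+O(\log\Lambda).$$
So $\nu\to0$ is equivalent to (\ref{flagthr}). Also, the hypothesis of the last assertion of the theorem implies (\ref{range}), with a smaller $\delta$.

Suppose that (\ref{range}) holds. Then a.a.s.\ $X$ is $(k-2)$-connected and $H_{k-1}(X)\cong\Z^{I_{k-1}}$. As $k-1\ge2$, the Hurewicz maps in dimensions $k-1$ and $k$ are onto. Represent bases of $H_{k-1}(X)$ and $H_k(X)$ by maps of spheres. The resulting map from a wedge of spheres to $X$ is a homology isomorphism of simply connected complexes, hence a homotopy equivalence. This proves the last assertion.

For the first assertion we may assume that $\nu$ is bounded or tends to infinity. If it is bounded, then (\ref{range}) holds by Remark \ref{rmkrange}. Up to an event of probability $o(1)$, the complex $X$ is then a wedge of $k$-spheres exactly when $H_{k-1}(X)=0$, which has probability $e^{-\nu}+o(1)$. If $\nu\to\infty$, then a.a.s.\ $H_{k-1}(X)\ne0$, so $X$ is not such a wedge.
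\end{proof}

Below the range (\ref{range}) we have shown that $H_d$ is nonzero, but we have not determined its torsion.

\medskip\noindent
{\bf Question:} {\it Let $d\ge1$. Is $H_d(X(n,p);\Z)$ a.a.s.\ torsion-free whenever $np^{d+1}\to\infty$?}

\end{document}
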